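# True complexity of linear maps and the limits of iterated Cauchy–Schwarz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the true complexity problem for arbitrary systems of integer linear maps and arbitrary directional box norms, in all sufficiently large characteristics. A tensor criterion decides whether the norm controls the average. When it does, the bound is polynomial and follows from Cauchy–Schwarz alone.

In every characteristic, we characterize the box norm bounds that have Cauchy–Schwarz proofs by identities in free groups. We also disprove the three general completeness conjectures of Manners, using an identity for cubic polynomials on a regular octagon.

## 1. Introduction

### 1.1. Cauchy–Schwarz arguments and box norms

Multidimensional patterns in additive combinatorics are usually controlled by Gowers norms in which each difference is confined to a prescribed direction. Given subspaces $\mathbf H=(H_1,\dots,H_r)$ of a finite-dimensional $\mathbb F_p$-space $W$, the *box norm* of $f\colon W^n\to\mathbb C$ is defined by
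$$\|f\|_{\mathbf H}^{2^r}=\mathop{\mathbb E}_{x\in W^n,\ h_l\in H_l^n}\ \prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}f(x+\omega_1h_1+\dots+\omega_rh_r),$$
where $\mathcal C$ is complex conjugation. Taking every $H_l=W$ gives the $U^r$-norm. Here is a typical inequality of the kind we shall prove.

**Example 1.1.1.** Let $\ell_1,\dots,\ell_5$ be the forms $a$, $b$, $a+b$, $2a+3b$, $3a+2b$, and let $A,B$ be the coordinate axes of $\mathbb F_p^2$. There is an absolute constant $M$ such that, for large $p$ and $1$-bounded functions,
$$\Bigl|\mathop{\mathbb E}_{x,y,a,b\in\mathbb F_p^n}f_0(x,y)\prod_{j=1}^5 f_j\bigl(x+\ell_j(a,b),y\bigr)\,g_j\bigl(x,y+\ell_j(a,b)\bigr)\Bigr|\le\|f_0\|_{A,A,B,B}^{2^{-M}}.$$
The usual argument takes three differences along each axis. No Gowers norm of $f_0$ controls this average.

In general, let $\Phi=(\phi_i\colon V\to W_i)_{i=0}^k$ be linear maps, with $\phi_0$ onto $W=W_0$, and put
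$$\Lambda_\Phi(f_0,\dots,f_k)=\mathop{\mathbb E}_{v\in V^n}\prod_{i=0}^kf_i(\phi_iv).$$
We ask which box norms of $f_0$ control $\Lambda_\Phi$.

The "100%" case gives a necessary condition. Whenever functions $F_i\colon W_i^n\to\mathbb R/\mathbb Z$ satisfy
$$\sum_{i=0}^kF_i(\phi_iv)=0\qquad(v\in V^n),\tag{1.1}$$
all differences $\partial_{h_1}\cdots\partial_{h_r}F_0$ with $h_l\in H_l^n$ must vanish. Testing only multilinear solutions leads to the following definition.

**Definition 1.1.2.** The pair $(\Phi,\mathbf H)$ satisfies the *tensor criterion* if
$$H_1\otimes\dots\otimes H_r\subseteq\phi_0^{\otimes r}\Bigl(\bigcap_{i=1}^k\ker\phi_i^{\otimes r}\Bigr).\tag{1.2}$$
Dually, whenever $r$-linear forms $B_i$ on $W_i$ satisfy $\sum_{i=0}^kB_i\circ\phi_i^{\otimes r}=0$, the form $B_0$ vanishes on $H_1\times\dots\times H_r$.

For linear *forms*, meaning $\dim W_i=1$, this says that $\phi_0^{\otimes r}$ is outside the span of the other $\phi_i^{\otimes r}$. That is the condition in the true complexity problem of Gowers and Wolf [GW]. Manners [M21] proved a polynomial bound by Cauchy–Schwarz when all the $\phi_i^{\otimes r}$ are linearly independent. He then asked how generally a 100% statement can be converted into an inequality in this way.

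For linear *maps* there is a new difficulty. Solutions of (1.1) need not be polynomials: they can involve arbitrary functions of some variables, and polynomials with such functions as coefficients. So there is no degree to lower. Our main result is that the tensor criterion nevertheless gives the full answer.

**Theorem 1.1.3.** *Let $k,r\ge1$. Let $\phi_i\colon\mathbb Q^d\to\mathbb Q^{d_i}$, $0\le i\le k$, be given by integer matrices, with $\phi_0$ surjective, and let $H_1,\dots,H_r$ be non-zero subspaces of $\mathbb Q^{d_0}$. There are constants $p_0$ and $M$ such that the following holds for every prime $p>p_0$, after reducing the maps and the lattices $H_l\cap\mathbb Z^{d_0}$ modulo $p$.*

*(a) If (1.2) holds over $\mathbb Q$, then for all $n\ge1$ and all $1$-bounded $f_0,\dots,f_k$,*
$$|\Lambda_\Phi(f_0,\dots,f_k)|\le\|f_0\|_{\mathbf H}^{2^{-M}}.$$
*This has a proof by iterated Cauchy–Schwarz in the sense of [M21].*

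*(b) Otherwise there are unimodular functions with $\Lambda_\Phi(f_0,\dots,f_k)=1$ and $\|f_0\|_{\mathbf H}$ arbitrarily small, for suitable $n$.*

There is no hypothesis on the ranks of the maps or the relative position of their kernels. The exponent is independent of $p$ and $n$, so (a) covers $\mathbb Z/p\mathbb Z$ as $p\to\infty$. For linear forms it includes the large characteristic case of [M21, Conjecture 1.1.7].

To deduce Example 1.1.1, note that no conic contains $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$, $(2,3)$ and $(3,2)$. Hence some $2$-tensor $\tau_1$ on the subspace $y=0$ is killed by the five maps $(x+\ell_j,y)$ and is sent by $\phi_0$ to $e_1\otimes e_1$. Define $\tau_2$ symmetrically. Then $\tau_1\otimes\tau_2$ verifies (1.2).

### 1.2. The limits of the method

Manners formulated three conjectures asserting, at different levels of generality, that Cauchy–Schwarz can prove every 100% implication [M21, Conjectures 7.2.1, 7.3.2, 7.4.1]. Their conclusions may contain many copies of the original function, each translated separately. We show that all three fail, even qualitatively.

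Let $\zeta\in\mathbb F_p$ have order $8$ and put $\lambda_a(x,y,z)=x+\zeta^ay+\zeta^{-a}z$. Every polynomial $F$ of degree at most $3$ satisfies the *octagon identity*
$$\sum_{a\in\mathbb Z/8}(-1)^aF(\lambda_a(x,y,z))=0.\tag{1.3}$$

**Theorem 1.2.1.** *Let $p\equiv1\pmod 8$. For every $n$ there is a $1$-bounded $f\colon\mathbb F_p^n\to\mathbb C$, having correlation at least $\frac18-p^{2-n/2}$ with a cubic phase, such that*
$$\Bigl|\mathop{\mathbb E}_{x,y,z}\prod_{a=0}^7\mathcal C^af(\lambda_a(x,y,z)+t_a)\Bigr|\le p^{2-n/2}$$
*for all $t_0,\dots,t_7\in\mathbb F_p^n$. Consequently Conjectures 7.2.1, 7.3.2 and 7.4.1 of [M21] are false.*

For box norm bounds, on the other hand, there is a completeness theorem in every characteristic. An elementary proof of a 100% statement adds and subtracts instances of (1.1) until the unwanted terms cancel. Informally, the proof is *ordered* if the instances can be listed so that, for each $i$, the terms involving $F_i$ cancel as they would in a free group. The precise notions are in Section 2.

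**Theorem 1.2.2.** *Over any field, and for non-zero $H_1,\dots,H_r$, control of $\Phi$ by $\mathbf H$ has a Cauchy–Schwarz proof if and only if it has an ordered proof. An ordered proof of length $N$ gives a derivation with at most $N2^N$ Cauchy–Schwarz steps.*

### 1.3. Techniques

By Theorem 1.2.2, the task in Theorem 1.1.3 is to put an elementary proof in order. Different indices $i$ demand different orders, so rearranging the terms is not enough.

The central construction is a substitute for commutative addition in a free group. It is a word in $m$ variables, with constants, whose value on a given finite alphabet does not depend on the order of its arguments. Such words allow us to order a *multiple* of any elementary proof. Two further inductions isolate the desired conclusion and remove the multiple.

### 1.4. Relation to previous work

For linear forms, the qualitative problem was settled by Gowers and Wolf, Green and Tao [GT], Hatami, Hatami and Lovett [HHL] and Altman [A]; see [M21] for the history. Cauchy–Schwarz proofs appear in [M18, CGS, M21]. For forms with independent tensor powers, the theorem of [M21] remains stronger than ours in two ways: it holds for every $p$, and its value of $M$ is far smaller. Our $p_0$ and $M$ depend on the coefficients, and we do not estimate them.

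Ordered cancellation comes from the study of entangled XOR games [BHKN, BH]. Braverman and Minzer [BM] recently showed that an ordered contradiction in such a game yields a Cauchy–Schwarz proof eliminating all the players. The idea of choosing the steps from the reading sequences of the words, used in Section 3.2, is theirs. We adapt it to retain an arbitrary function and end at its box norm. They also report that an unordered contradiction does not suffice in general. Section 4 shows that a multiple of it can always be ordered.

Two devices in Section 4 are borrowed. Lemma 4.1.1 is a form of Newton interpolation, close to Moore's proof that simplicial groups are Kan complexes. Treating one tuple at a time is familiar from the theory of cyclic terms in universal algebra [BKMMN].

### 1.5. Outline of the remainder of the paper

Section 2 sets up the two notions of proof, and Section 3 shows that they are equivalent. Section 4 constructs symmetric words. We prove Theorem 1.1.3 in Section 5 and Theorem 1.2.1 in Section 6. Section 7 states what remains open.

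## 2. The Cauchy–Schwarz framework

### 2.1. Linear data

A *linear datum* is a finite family of linear maps $\phi_i\colon V\to W_i$ between finite-dimensional spaces. One index, called $0$, is *marked*. We use the two operations of [M21, §2.1], keeping track of this index only.

- $\operatorname{CS}(S)$, for a set $S$ of unmarked indices. Replace $V$ by
$$\{(v,v')\in V^2:\phi_iv=\phi_iv'\text{ for all }i\in S\}.$$
Discard $S$, and replace every other index $i$ by a left copy $\phi_iv$ and a right copy $\phi_iv'$. One copy of $0$ is marked; by symmetry we take the left.
- A *morphism step*. Pass to a datum $(\psi_j\colon U\to U_j)$, given a linear map $\theta\colon U\to V$ such that $\phi_0\theta=\psi_0$ and every other $\phi_i\theta$ is zero or factors through an unmarked $\psi_j$.

Write $\Phi\vdash^M\Psi$ if such steps lead from $\Phi$ to $\Psi$, with at most $M$ of the first kind. Over $\mathbb F_p$, this implies
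$$|\Lambda_\Phi((f_i))|^{2^M}\le|\Lambda_\Psi((g_j))|\tag{2.1}$$
for some $1$-bounded $g_j$, where $g_0$ is a translate of $f_0$. Indeed, for $\operatorname{CS}(S)$ one conditions on $(\phi_iv)_{i\in S}$ and applies Cauchy–Schwarz. For a morphism one restricts to the best coset of $\theta(U^n)$.

Let $\Xi_{\mathbf H}$ be the datum on $W\oplus H_1\oplus\dots\oplus H_r$ with marked map $\xi_0=x+h_1+\dots+h_r$, and with $\xi_l$ the projection omitting $h_l$. The usual $r$ applications of Cauchy–Schwarz give
$$|\Lambda_{\Xi_{\mathbf H}}(g_0,\dots,g_r)|\le\|g_0\|_{\mathbf H}.\tag{2.2}$$
A *Cauchy–Schwarz proof of control by $\mathbf H$* is a derivation $\Phi\vdash^M\Xi_{\mathbf H}$.

### 2.2. Ordered proofs

Write $\mathsf F(X)$ for the free group with generators $[x]$, $x\in X$. A map of sets induces maps of free groups and free modules, which we denote by the same symbol. For elements of a vector space, define the *cube word* by $\square(x)=[x]$ and
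$$\square(x;h_1,\dots,h_r)=\square(x+h_r;h_1,\dots,h_{r-1})\,\square(x;h_1,\dots,h_{r-1})^{-1}.$$
It is trivial if some $h_l=0$, and it satisfies
$$\square(x;\dots,h+h')=\square(x+h';\dots,h)\,\square(x;\dots,h').\tag{2.3}$$

For a finite-dimensional space $U$, think of $y\in\operatorname{Hom}(U,V)$ as the instance $v=y(u)$ of (1.1). Each $\phi_i$ acts on such maps by composition.

**Definition 2.2.1.** Let $L(\Phi,U)\le\mathsf F(\operatorname{Hom}(U,W))$ consist of the elements $\phi_0(w)$, where $w\in\mathsf F(\operatorname{Hom}(U,V))$ has exponent sum zero and $\phi_i(w)=1$ for all unmarked $i$. We say $(\Phi,\mathbf H)$ *has an ordered proof* if
$$\square(x;h_1,\dots,h_r)\in L(\Phi,U)\tag{2.4}$$
for all $U$, all $x\in\operatorname{Hom}(U,W)$ and all $h_l\in\operatorname{Hom}(U,H_l)$.

By precomposition, it suffices to check the *universal case*, in which $U=W\oplus H_1\oplus\dots\oplus H_r$ and $x,h_l$ are the projections. A word $w$ witnessing this case is an *ordered proof*. When $\phi_0$ is surjective, $L(\Phi,U)$ is a normal subgroup.

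## 3. A proof of Theorem 1.2.2

### 3.1. From Cauchy–Schwarz to words

Neither operation enlarges $L(\Phi,U)$. For a morphism, apply $\theta$ to a witnessing word. For $\operatorname{CS}(S)$, let $w$ be a witness in the new datum, with left and right projections $w_L,w_R$. These have the same image under $\phi_i$ for $i\in S$. Both are killed by the other unmarked maps, and $\phi_0(w_R)=1$. So $w_Lw_R^{-1}$ witnesses the same element in the old datum.

The datum $\Xi_{\mathbf H}$ satisfies (2.4). To see this, place $x,h_1,\dots,h_r$ in their respective summands and form the cube word. The map $\xi_l$ kills its $l$th side, and hence the word. This proves the "only if" direction.

### 3.2. Bracket sequences

For the converse we carry a string $[y_1]^{\varepsilon_1}\cdots[y_N]^{\varepsilon_N}$ through the derivation, where $y_a\in\operatorname{Hom}(U,V)$ and $\varepsilon_a=\pm1$. The *word of index $i$* is its letter-by-letter image under $\phi_i$. Every unmarked word will always be trivial in the free group.

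Reduce such a word from left to right. Record ")" when the new letter cancels the last surviving letter, and "(" otherwise. This is its *bracket sequence*. It is balanced, and matching brackets carry mutually inverse letters. Order these sequences lexicographically, with "(" the larger symbol.

Suppose some unmarked indices have been declared *bad*. An *elimination step* is as follows. Let $\pi$ be the largest sequence of a bad index, and let $S$ be the set of bad indices having that sequence. For a position $a$, let $\rho(a)$ be the opening position of the pair of $\pi$ containing $a$. Apply $\operatorname{CS}(S)$, and replace $y_a$ by $(y_a,y_{\rho(a)})$. This pair takes values in the new space, by the definition of $S$.

**Lemma 3.2.1.** *An elimination step leaves the marked word unchanged and all unmarked words trivial. Both copies of any bad index outside $S$ have bracket sequence smaller than $\pi$.*

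*Proof.* The left words are unchanged. The right words are images of $\prod_a[y_{\rho(a)}]^{\varepsilon_a}$, which cancels according to $\pi$.

Let $i\notin S$ be bad, and let $a$ be the first position at which its sequence differs from $\pi$. There its sequence has ")" and $\pi$ has "(", so $\rho(a)=a$. Every pair completed before $a$ is common to the two sequences. Therefore $\phi_iy_{\rho(b)}=\phi_iy_b$ for all $b\le a$. The right copy of $i$ thus has the same first $a$ brackets as $i$. ∎

Suppose badness is defined so that, after each step, every bad index is a copy of a previously bad index. Then after at most $2^N$ steps no bad index remains.

### 3.3. Finishing the proof

Work in the universal case, and start with the inverse of an ordered proof. Its marked word reduces to
$$\square(x;h_1,\dots,h_r)^{-1}=[\tau_1]^{\pm1}\cdots[\tau_m]^{\pm1},\qquad m=2^r.\tag{3.1}$$
The $\tau_a$ are the distinct vertices of the cube. The last is $\tau_m=\xi_0$, and each of the others factors through some $\xi_l$ with $l\ge1$.

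*First we reduce the marked word.* Suppose it has two adjacent inverse letters. Rotate the string so that they occupy positions $1,2$; the unmarked words remain trivial. Call an unmarked index bad if $\phi_iy_1\ne\phi_iy_2$.

A bad sequence begins with two opening brackets, so an elimination step has $\rho(1)=1$ and $\rho(2)=2$. Thus both copies of every index retain its first two letters, and only copies of bad indices are bad. Eventually no bad index remains. Delete the first two letters of the string and undo the rotation. The unmarked words are still trivial, and the marked word has lost the chosen pair.

Repeating this, we reach a string of length $m$ whose marked word is exactly (3.1).

*Next we remove the other functions.* Now call an unmarked index bad unless it takes values in $W$ and all its letters belong to $\{\tau_1,\dots,\tau_{m-1}\}$. Copies of an unmarked index that is not bad are not bad. Position $m$ is always a closing bracket, so $\rho(a)<m$ for every $a$. Hence the right copy of the marked index is not bad either. Again we can eliminate all bad indices.

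In the resulting datum take $\theta=y_m$. Its marked value is $\xi_0$, and every unmarked value factors through some $\xi_l$ with $l\ge1$. This is a morphism step to $\Xi_{\mathbf H}$. We have used at most $N$ rounds of at most $2^N$ steps each. ∎

## 4. Symmetric words

### 4.1. Interpolation

Let $Y$ be a finite non-empty alphabet. A *word with constants in $Y$* is an element $u\in\mathsf F(Y\sqcup\{z_1,\dots,z_m\})$. Its *degree* in $z_i$ is the exponent sum of $z_i$. We omit square brackets in this section. The word is *symmetric on $Y$* if
$$u(y_1,\dots,y_m)=u(y_{\pi(1)},\dots,y_{\pi(m)})\quad\text{in }\mathsf F(Y)$$
for all $y\in Y^m$ and all permutations $\pi$.

**Lemma 4.1.1.** *Let $a_1,\dots,a_m\in Y$ be distinct and let $v_1,\dots,v_m\in\mathsf F(Y)$. Suppose that, for all $i<j$, the substitution $a_j\mapsto a_i$ makes $v_i$ and $v_j$ equal. Then some word $q(z)$ with constants in $Y$ satisfies $q(a_i)=v_i$ for all $i$.*

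*Proof.* Suppose $q$ is correct at $a_1,\dots,a_{j-1}$. The error $e=q(a_j)^{-1}v_j$ is killed by each substitution $a_j\mapsto a_i$ with $i<j$. Obtain $e'(z)$ by replacing every $a_j$ in $e$ by $z$. Then $e'(a_i)=1$ for $i<j$, and $e'(a_j)=e$. So $qe'$ is correct at $a_1,\dots,a_j$. ∎

### 4.2. Building symmetric words

**Proposition 4.2.1.** *For every $m\ge1$ and every $Y$, there is a word in $m$ variables that is symmetric on $Y$ and has the same positive degree in each variable.*

*Proof.* We induct on $m$, for all alphabets at once. For $m=1$ take $z_1$. Let $m\ge2$. Call an $m$-tuple of words $T=(T_1,\dots,T_m)$ *equivariant on $Y$* if the map $T\colon Y^m\to\mathsf F(Y)^m$ commutes with permutations of coordinates. Such a map sends constant tuples to constant tuples.

**Claim.** *Given $Y$ and one tuple $y\in Y^m$, there is $T$, equivariant on $Y$, such that $T(y)$ is constant and every $T_i$ has the same positive degree in every variable.*

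Adjoin new letters $a_1,\dots,a_m$ to $Y$. By induction, choose a word $u$ in $m-1$ variables that is symmetric on the enlarged alphabet, of degree $N>0$ in each variable. Put
$$v_i=u(a_1,\dots,\widehat{a_i},\dots,a_m).$$
By symmetry, $v_i=u(a_j,\dots)$ and $v_j=u(a_i,\dots)$ with the same remaining arguments. So they become equal under $a_j\mapsto a_i$.

Lemma 4.1.1 gives $q$ with $q(a_i)=v_i^{-1}$. In the abelianization, $q(a_1)-q(a_2)=N(a_1-a_2)$, so $q$ has degree $N$. The word
$$t(z_1,\dots,z_m)=q(z_1)\,u(z_2,\dots,z_m)$$
has degree $N$ in each variable, is symmetric in its last $m-1$ variables, and equals $1$ at every permutation of $(a_1,\dots,a_m)$.

Substitute $a_i\mapsto y_i$ in the constants of $t$, and set
$$T_i(z)=t(z_i,z_1,\dots,\widehat{z_i},\dots,z_m).$$
Then $T$ is equivariant on $Y$ and $T(y)=(1,\dots,1)$. This proves the claim.

We now process all the tuples of $Y^m$ in turn. We maintain a tuple of words $R$, initially $(z_1,\dots,z_m)$, which is equivariant on $Y$ and sends each processed tuple to a constant tuple.

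Let $y$ be the next tuple, and let $Y'\subset\mathsf F(Y)$ be the finite set of coordinates of elements of $R(Y^m)$. Apply the claim to $R(y)$, treating $Y'$ as an abstract alphabet. Interpret the constants of the resulting $T$ in $\mathsf F(Y)$, and replace $R$ by $T\circ R$. This is equivariant on $Y$. It sends $y$ to a constant tuple, and still does so for all earlier tuples. Each coordinate has the same positive degree in every variable.

At the end, every $R(y)$ is constant. By equivariance, $R_1$ is symmetric on $Y$. ∎

**Corollary 4.2.2.** *Let $X$ be a set and let $c\in\mathbb Z[X]$ have coefficient sum zero. There are $N\ge1$ and $w\in\mathsf F(X)$, with abelianization $Nc$, such that every map of sets $\phi\colon X\to X'$ with $\phi(c)=0$ also has $\phi(w)=1$.*

*Proof.* We may assume $c\neq0$. Write $c=\sum_{a=1}^mx_a-\sum_{a=1}^mx_a'$, and take $u$ from Proposition 4.2.1 for the alphabet of letters occurring. Set
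$$w=u(x_1,\dots,x_m)\,u(x_1',\dots,x_m')^{-1}.$$
If $\phi(c)=0$, then $\phi(x_a')=\phi(x_{\pi(a)})$ for some permutation $\pi$. Since $u(x_1,\dots,x_m)=u(x_{\pi(1)},\dots,x_{\pi(m)})$, it follows that $\phi(w)=1$. ∎

## 5. A proof of Theorem 1.1.3

### 5.1. The structure of the proof

Throughout this section, $\Phi$ and $\mathbf H$ are rational and as in Theorem 1.1.3.

**Lemma 5.1.1 (Key lemma).** *If $(\Phi,\mathbf H)$ satisfies the tensor criterion, then it has an ordered proof over $\mathbb Q$.*

*Proof of Theorem 1.1.3 given this lemma.* An ordered proof is a finite string of rational matrices, and its validity depends only on equalities between their images. For all large $p$, it therefore reduces to an ordered proof over $\mathbb F_p$ of the same length. Part (a) follows from Theorem 1.2.2, (2.1) and (2.2).

If the criterion fails, choose integral forms $B_i$ with $\sum_iB_i\circ\phi_i^{\otimes r}=0$, and integral $a_l\in H_l$ with $B_0(a_1,\dots,a_r)\neq0$. For $n=r$, put $f_i=e_p(B_i)$ on $W_i^r$, where $e_p(t)=e^{2\pi it/p}$. Then $\Lambda_\Phi=1$.

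Consider the cube based at $0$ whose $l$th side is $a_l$, placed in the $l$th coordinate of $W^r$. Its contribution to the box norm is $e_p(\pm B_0(a_1,\dots,a_r))$, which is not $1$ for large $p$. So $\|f_0\|_{\mathbf H}<1$, and tensor powers give (b). ∎

We prove the key lemma in three stages. We find an unordered proof, order a multiple of it, and remove the multiple.

### 5.2. From tensors to elementary proofs

Fix $U$, and write $X=\operatorname{Hom}(U,V)$ and $X_i=\operatorname{Hom}(U,W_i)$. In this subsection products are taken in group algebras, so $[x][y]=[x+y]$.

**Lemma 5.2.1.** *Assume (1.2), and let $h_l\in\operatorname{Hom}(U,H_l)$. There is $c\in\mathbb Q[X]$ with $\phi_i(c)=0$ for $i\ge1$ and $\phi_0(c)=\prod_l([h_l]-1)$.*

*Proof.* Let $K_i=\ker(X\to X_i)$. Let $I_i=\ker(\mathbb Q[X]\to\mathbb Q[X_i])$, the ideal generated by $[\kappa]-1$ for $\kappa\in K_i$. Choose lifts $\tilde h_l\in X$ of the $h_l$. We must show that
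$$\beta:=\prod_l([\tilde h_l]-1)\in J:=I_0+\bigcap_{i\ge1}I_i.$$

We first find $s\in\mathbb Q[X]$, with non-zero coefficient sum, such that $s\beta\in J$. Choose a full lattice $\Gamma\subset X$ containing the $\tilde h_l$. The Laurent polynomial ring $R=\mathbb Q[\Gamma]$ is Noetherian. Its completion at the augmentation ideal $\mathfrak m$ is $\widehat R=\prod_j\operatorname{Sym}^jX$, via $[\gamma]\mapsto\exp\gamma$.

Since $\exp\gamma-1$ is a unit times $\gamma$, the ideal $I_i\cap R$ generates $K_i\widehat R$, and $\beta$ is a unit times $\tilde h_1\cdots\tilde h_r$. Tensoring (1.2) with $(U^*)^{\otimes r}$ and passing to symmetric powers gives
$$\tilde h_1\cdots\tilde h_r\in K_0\widehat R+\bigcap_{i\ge1}K_i\widehat R.$$
The map $R_{\mathfrak m}\to\widehat R$ is faithfully flat, so it respects finite intersections of ideals and detects membership. This gives the required $s\in R\setminus\mathfrak m$.

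We remove $s$ by induction on $k$, the case $k=0$ being trivial. The criterion survives deletion of any index $i\ge1$, so $\beta\in I_0+\bigcap_{j\ne0,i}I_j$. Hence $I_i\beta\subseteq J$, and this also holds for $i=0$. The class of $\beta$ modulo $J$ is therefore invariant under translation by $K=\sum_iK_i$.

Write $X=K\oplus C$. Every $I_i$ is extended from $\mathbb Q[K]$, so
$$\mathbb Q[X]/J\cong(\mathbb Q[K]/J')\otimes\mathbb Q[C]$$
for some ideal $J'$. This is a free module over the domain $\mathbb Q[C]$. On the class of $\beta$, the element $s$ acts through its projection to $\mathbb Q[C]$. That projection is non-zero, since its coefficient sum is non-zero. Thus $\beta\in J$. ∎

### 5.3. Ordering a multiple

Corollary 4.2.2 handles the indices that cancel completely. We also need exact control of the marked word. For a set $X$ with base point $*$, let $\mathsf F_*(X)$ and $\mathbb Z_*[X]$ be the quotients of $\mathsf F(X)$ and $\mathbb Z[X]$ in which $[*]$ is trivial.

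**Lemma 5.3.1.** *Let $\phi_i\colon X\to X_i$, $0\le i\le k$, be maps of pointed sets, with $\phi_0$ surjective. Suppose that $c\in\mathbb Z_*[X]$ satisfies $\phi_i(c)=0$ for $i\ge1$ and $\phi_0(c)=D[\sigma]$, where $D\ge1$. Then there are $w\in\mathsf F_*(X)$ and $N\ge1$ with $\phi_i(w)=1$ for $i\ge1$ and $\phi_0(w)=[\sigma]^N$.*

*Proof.* We induct on $k$. The cases $k=0$ and $\sigma=*$ are clear.

Join $x,x'\in X$ if $\phi_ix=\phi_ix'$ for some $0\le i\le k$. Different components have disjoint images under each map. The preimages of $\sigma$ lie in the component of $*$: otherwise the part of $c$ in their component would have coefficient sum $D$ by $\phi_0$, and $0$ by $\phi_1$. Restricting to this component and its images, we may assume $X$ is connected.

Let $L=\phi_0\bigl(\bigcap_{i\ge1}\ker\phi_i\bigr)$, a normal subgroup of $\mathsf F_*(X_0)$, and let $Q$ be the quotient. We must show that $[\sigma]$ has finite order in $Q$.

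*Some power of $[\sigma]$ is central in $Q$.* By induction, for each $i\ge1$ there is a word $w_i$ killed by all $\phi_j$ with $j\ne0,i$, and with $\phi_0(w_i)=[\sigma]^{N_0}$. Taking powers makes $N_0$ independent of $i$. If $\phi_ix=\phi_ix'$, the commutator of $w_i$ with $[x][x']^{-1}$ is killed by all of $\phi_1,\dots,\phi_k$. So $[\sigma]^{N_0}$ commutes in $Q$ with $[\phi_0x][\phi_0x']^{-1}$. The same is trivially true if $\phi_0x=\phi_0x'$. Following paths from $*$, we see that $[\sigma]^{N_0}$ commutes with every generator.

*This central element has finite order.* Adjoin a letter $v$ to $X$, with $\phi_0v=\sigma$ and $\phi_iv=*$ for $i\ge1$. Lift $c-D[v]$ to $\mathbb Z[X\sqcup\{v\}]$, choosing the coefficient of $*$ to make the total zero. This element is killed by all of $\phi_0,\dots,\phi_k$. Corollary 4.2.2 gives a word killed by all these maps, in which $v$ has exponent sum $-N_1D$ for some $N_1\ge1$.

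Replace each letter by its $N_0$th power, an operation commuting with the $\phi_i$, and call the result $\tilde w$. Delete $v$ from $\tilde w$ to obtain $w'\in\mathsf F_*(X)$. Then $\phi_i(w')=1$ for $i\ge1$, so $\phi_0(w')\in L$. By centrality, in $Q$ we have
$$1=\phi_0(\tilde w)=\phi_0(w')\,[\sigma]^{-N_0N_1D}=[\sigma]^{-N_0N_1D}.\qquad∎$$

Say that $\mathbf H$ has property $(O_N)$ if $\square(x;h_1,\dots,h_r)^N\in L(\Phi,U)$ for all $U,x,h_l$ as in Definition 2.2.1. We are aiming for $(O_1)$.

**Lemma 5.3.2.** *Property $(O_N)$ is independent of the order of $H_1,\dots,H_r$. If (1.2) holds, then $(O_N)$ holds for some $N\ge1$.*

*Proof.* Take $U=H_1\oplus\dots\oplus H_r$. A linear map $y$ on $U$ is a sum $y_1+\dots+y_r$, where $y_l$ is supported on $H_l$. Call $y$ *degenerate* if some $y_l=0$. Let $X$ and $X_i$ be the sets $\operatorname{Hom}(U,V)$ and $\operatorname{Hom}(U,W_i)$, with all degenerate maps collapsed to a base point. Let $h_l\colon U\to H_l\subseteq W$ be the projections, and put $\sigma=h_1+\dots+h_r$.

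We claim that $(O_N)$ is equivalent to the existence of $w\in\mathsf F_*(X)$ with
$$\phi_0(w)=[\sigma]^N,\qquad\phi_i(w)=1\quad(i\ge1).\tag{5.1}$$
Collapsing degenerate letters turns $\square(0;h_1,\dots,h_r)$ into $[\sigma]$, so $(O_N)$ implies (5.1).

Conversely, the substitution $[y]\mapsto\square(0;y_1,\dots,y_r)$ kills degenerate letters and commutes with the $\phi_i$. Applied to (5.1), it shows that $\square(0;h_1,\dots,h_r)^N\in L(\Phi,U)$. We obtain arbitrary sides by precomposition. We obtain an arbitrary base $x$ by adding a lift of $x$ to every letter.

Condition (5.1) does not involve an ordering of the $H_l$, which proves the first assertion. For the second, take $c$ from Lemma 5.2.1, clear denominators and collapse degenerate letters. The result satisfies the hypothesis of Lemma 5.3.1. ∎

### 5.4. Removing the multiple

**Lemma 5.4.1.** *Suppose $\mathbf H$ satisfies (1.2), and the tuple obtained by repeating one of its entries has $(O_1)$. Then $\mathbf H$ has $(O_1)$.*

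*Proof.* By Lemma 5.3.2, we may assume the longer tuple is $(H_1,\dots,H_r,H_r)$. Work modulo $L(\Phi,U)$. The hypothesis says that
$$\square(x+h';h_1,\dots,h_r)=\square(x;h_1,\dots,h_r)$$
for all $h'\in\operatorname{Hom}(U,H_r)$. By (2.3), the cube word is then a homomorphism in $h_r$. Choose $N$ such that $(O_N)$ holds. Then
$$\square(x;h_1,\dots,h_r)=\square(x;h_1,\dots,h_r/N)^N=1.\qquad∎$$

*Proof of Lemma 5.1.1.* For each $i\ge1$, some $H_{l(i)}$ is contained in $\phi_0(\ker\phi_i)$. Indeed, let $q$ be the quotient map $W\to W/\phi_0(\ker\phi_i)$. Then $q\phi_0$ factors through $\phi_i$, so (1.2) gives $q(H_1)\otimes\dots\otimes q(H_r)=0$.

Form a longer tuple by repeating each $H_l$ exactly $k$ times. Given a cube with these directions, lift its base and sides to $\operatorname{Hom}(U,V)$. For the side belonging to the $i$th copy of $H_{l(i)}$, choose a lift with values in $\ker\phi_i$. Every unmarked map kills a side of the lifted cube word, so the longer tuple has $(O_1)$.

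Since $\phi_0$ is surjective, adding directions preserves (1.2). We may therefore remove the repetitions one at a time using Lemma 5.4.1. ∎

This completes the proof of Theorem 1.1.3.

## 6. A proof of Theorem 1.2.1

### 6.1. The construction

An *octagon* in an $\mathbb F_p$-space is a sequence $u_a=\alpha+\zeta^a\beta+\zeta^{-a}\gamma$ indexed by $\mathbb Z/8$. By Fourier inversion, a sequence is an octagon exactly when
$$\widehat u_j:=\sum_a(-1)^a\zeta^{ja}u_a=0\qquad(-2\le j\le2).\tag{6.1}$$

Identify $\mathbb F_p^n$ with $\mathbb F_{p^n}$. For $u=(s,\xi_1,\xi_2)\in\mathbb F_{p^n}\times\mathbb F_p^2$, define the quadratic form
$$Q_u(x)=\operatorname{Tr}\bigl(sx^2+\xi_1x^{p+1}+\xi_2x^{p^2+1}\bigr).$$
Its radical is the set of roots of
$$\xi_2x^{p^4}+\xi_1x^{p^3}+2s^{p^2}x^{p^2}+\xi_1x^p+\xi_2x.$$
So $Q_u$ has rank at least $n-4$ whenever $u\ne0$. A quadratic phase of such rank has mean at most $p^{2-n/2}$ in modulus.

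Put $\eta_b=(\zeta^b,\zeta^{-b})$. Let $c_0=e^{2\pi i/3}$, and let $c_b=1$ for $b\ne0$. Define
$$f(x)=\frac18\sum_{b\in\mathbb Z/8}c_b\,e_p\bigl(\operatorname{Tr}(x^3)+Q_{(0,\eta_b)}(x)\bigr).$$
The rank bound gives the stated correlation with any one of the eight cubic phases.

Expand the octagon average as a sum over functions $b\colon\mathbb Z/8\to\mathbb Z/8$, with coefficients $8^{-8}\prod_a\mathcal C^ac_{b(a)}$. In each term, the cubic part of the phase vanishes by (1.3). The quadratic part is
$$\sum_a(-1)^aQ_{u_a}(\lambda_a(x,y,z)),\qquad u_a=(3t_a,\eta_{b(a)}).$$
As a block matrix in $x,y,z$, this form has the matrices of all five forms $Q_{\widehat u_j}$ among its blocks. By (6.1), the phase has mean at most $p^{2-n/2}$ in modulus unless both $(t_a)$ and $(\eta_{b(a)})$ are octagons.

If $(t_a)$ is not an octagon, we are done. If it is, a change of variables makes every $t_a$ zero. The terms for which $(\eta_{b(a)})$ is an octagon then have identically zero phase. It remains to show that their coefficients sum to zero.

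For such a term, $\eta_{b(a)}=(A(\zeta^a),A'(\zeta^a))$, where $A,A'$ are Laurent polynomials with exponents in $\{-1,0,1\}$. The Laurent polynomial $AA'-1$ has exponents in $[-2,2]$ and eight non-zero roots, so it vanishes. Hence $A$ is a monomial. The relevant functions are therefore exactly
$$b(a)=b_0+ea,\qquad b_0\in\mathbb Z/8,\quad e\in\{0,1,-1\}.$$
The eight with $e=0$ have $\prod_a\mathcal C^ac_{b(a)}=1$. Of the other sixteen, eight give $c_0$ and eight give $\overline{c_0}$. The total is $8(1+c_0+\overline{c_0})=0$, which proves the estimate.

### 6.2. Consequences for the conjectures

Let $\operatorname{GC}_3$ be the datum on $\mathbb F_p^4$ with marked map $x_1+\dots+x_4$ and four other maps, each omitting one coordinate. A cubic phase in $x_1+\dots+x_4$ is a product of four unimodular functions, each omitting one variable. So our $f$ has $|\Lambda_{\operatorname{GC}_3}|\ge\frac18-o(1)$ for a suitable choice of the other functions.

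A Cauchy–Schwarz derivation of the octagon datum from $\operatorname{GC}_3$, with its eight functions alternately translates of $f$ and $\overline f$, would bound some octagon average below independently of $n$. Hence no such derivation exists. We check that each conjecture predicts one.

Conjecture 7.4.1 of [M21] applies because $\sum_a(-1)^a\lambda_a^{\otimes t}=0$ for $0\le t\le3$.

For Conjecture 7.2.1, the functional equation of $\operatorname{GC}_3$ forces all fourth differences of the marked function to vanish. Since $p>3$, that function is a constant plus a classical polynomial of degree at most $3$ [TZ, Lemma 1.7]. It therefore satisfies (1.3), in every dimension $n$.

Conjecture 7.3.2 assumes a derivation using the additional Eliminate rule of [M21, Definition 7.3.1]. By the previous paragraph and duality, $\sum_a(-1)^a[\lambda_a]$ lies in the fourth power of the augmentation ideal of $\mathbb Z[(\mathbb F_p^3)^*]$. It is thus a sum of four-dimensional cube relations. (The negative of a cube relation is another one.)

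Each cube relation is derivable from $\operatorname{GC}_3$, by [M21, §3.1] and a morphism. Eliminate along the empty matching, followed by a diagonal morphism, combines them. To cancel two equal terms of opposite sign, apply Eliminate to those two terms and the relation $F(x)-F(x)=0$. That relation is derived by applying Cauchy–Schwarz to all four unmarked indices of $\operatorname{GC}_3$ at once. So the hypothesis of Conjecture 7.3.2 holds as well. ∎

## 7. Conjectures

We used large characteristic to pass from $\mathbb Q$ to $\mathbb F_p$, and in particular to divide by $N$ in Lemma 5.4.1. For small $p$, the natural hypothesis is the full 100% statement.

**Conjecture 7.1.** *Let $p$ be any prime. Suppose that, for every $n$, every solution of (1.1) satisfies $\partial_{h_1}\cdots\partial_{h_r}F_0=0$ for all $h_l\in H_l^n$. Then $(\Phi,\mathbf H)$ has an ordered proof.*

By Theorem 1.2.2, this says exactly that Cauchy–Schwarz is complete for box norm bounds in every characteristic.

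The octagon example depends on prescribing eight functions in the conclusion. We do not know whether [M21, Conjecture 7.3.2] holds when only one function is prescribed and the target datum is otherwise arbitrary.
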